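\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\St}{{\rm St}}\newcommand{\Cor}{{\rm Cor}}\newcommand{\cor}{{\rm cor}}
\newcommand{\cC}{{\cal C}}\newcommand{\bH}{{\bf H}}\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Cusp forms on $GL_5$ and the size of the cyclotomic Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

{\bf Abstract}. For every prime $p\ge5$ we find the dimension of the ``weight $=$ depth'' part of the level $p$ motivic cyclotomic Hopf algebra in weights at most five. In weight five it is an explicit polynomial in $p$ minus the number of certain cuspidal automorphic representations of $GL_5$ and $GL_4$ of conductor $p$. We deduce that two conjectures of Goncharov are false. The dimensions are not polynomials in $p$. The depth graded double shuffle relations, which we prove to be complete on the diagonal in depth four, are incomplete in depth five.

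\medskip
{\bf 1. Two conjectures}. Throughout, $p\geq 5$ is prime. The motivic multiple polylogarithms at $p$-th roots of unity span a Hopf algebra ${\cal Z}(\mu_p)$, graded by weight and filtered by depth [G]. It describes the action of the motivic Galois group on $\pi_1({\mathbb G}_m-\mu_p)$. Let $d_w(p)$ be its dimension in weight $w$, and $d_{w,m}(p)$ that of the graded piece of depth $m$. Let $\cC$ be its Lie coalgebra of indecomposables, with graded pieces $\cC_{w,m}$.

The dihedral Lie coalgebra ${\cal D}_{w,m}$ is defined by the double shuffle and distribution relations modulo lower depth. Goncharov constructed a surjection $\nu_{w,m}:{\cal D}_{w,m}\to\cC_{w,m}$, and used it to relate $\cC$ to the cohomology of the group $\Gamma_1(m;p)\subset GL_m(\Z)$. He made two predictions for prime level.

\begin{itemize}
\item $\nu_{m,m}$ is an isomorphism for every $m$ ([G], Conjecture 1.11).
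\item $d_w(p)$ and $d_{w,m}(p)$ are polynomials in $p$ ([G], Conjecture 10.11).
\end{itemize}

In depths three and four, cusp forms on $GL_3$ and $GL_4$ contribute to two adjacent cohomology groups and cancel from the dimension. We show that in depth five the cancellation fails.

\medskip
{\bf 2. The main results}. Let $\delta_k$ be the discrete series of $GL_2(\R)$ of weight $k$. Let $h_5(p)$ and $h_4(p)$ be the numbers of cuspidal automorphic representations of $GL_5$ and $GL_4$ over $\Q$ with conductor $p$ and archimedean components $\delta_5\times\delta_3\times 1$ and $\delta_5\times\delta_3$ respectively. Put $h(p)=h_5(p)+h_4(p)$ and
$$
s_1=\frac{p-3}{2},\qquad s_2=\frac{(p-5)(p-7)}{24},\qquad s_4=\frac{(p-1)(p-3)}{8}.
$$
These count the nontrivial even characters modulo $p$, and the cusp forms of weights $2$ and $4$ on $\Gamma_1(p)$.

\begin{theorem}\label{A} One has $h(p)=\dim H^6(\Gamma_1(5;p),\Q)$, and
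$$
\sum_{m\ge0}d_{m,m}(p)\,t^m\ \equiv\ \frac{1}{(1-t)\,\bigl(1-s_1t+s_2t^2-s_4t^4+h(p)\,t^5\bigr)}\pmod{t^6}.
$$
\end{theorem}

\begin{theorem}\label{B} The map $\nu_{4,4}$ is an isomorphism. The kernel of $\nu_{5,5}$ has dimension at least $h(p)$. It is nonzero for $p=37$ and for all sufficiently large $p\equiv1\pmod 4$.
\end{theorem}

\begin{theorem}\label{C} a) No polynomial agrees with $d_{5,5}(p)$ at all primes $p\ge29$.

b) The functions $d_1(p),\dots,d_5(p)$ are not all polynomials on the set of primes $p\ge5$.
\end{theorem}

We do not settle Goncharov's conjecture at level one. Nor do we exclude that $d_{5,5}(p)$ becomes a polynomial beyond some larger bound. By Lemma \ref{selfdual}, that would force the existence, for every large $p\equiv3\pmod4$, of $\gg p^2$ representations counted by $h(p)$, none of them self-dual.

\medskip
{\bf 3. Earlier work}. Goncharov treated depths $m\le3$ in [G1], [G2], [G]; see also Zhao [Z]. (Theorem \ref{A} gives $\dim\cC_{3,3}=(p-3)(p^2-25)/48$. This corrects the value in [G], Corollary 10.10.) In [G3] he compared the modular and Voronoi complexes in rank four, a result on which we rely. He also conjectured there that the primitive elements of $\cC_{4,4}$ are described by modular forms of weight four. Section 4 shows that they correspond to the cusp forms. The mechanism is a cyclotomic analogue of the one proposed by Brown [Br] for multiple zeta values, where cuspidal relations of depth two should produce generators of depth four.

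Koszul duality for Steinberg modules over fields was established in [MPW]. Charlton, Radchenko and Rudenko [CRR] connected it with polylogarithms and conjectured a version over $\Z$. Section 2 proves the case of rank five. The filtration used there is of Bass--Tate type, as in their proof of Bykovski\u\i's theorem.

\medskip
{\bf 4. The plan}. Section 2 resolves the Steinberg module in rank five by a Lie coalgebra spanned by unimodular simplices. Section 3 computes its coinvariants from Franke's spectral sequence. They have $h(p)$ primitive elements in weight five. Section 4 shows that all the primitive elements of weight four survive in $\cC$. Section 5 shows that none of weight five do. Section 6 finds the parity of $h(p)$ for enough primes.

\section{The Steinberg module in rank five}

{\bf 1. Koszul sets of letters}. Let $\Lambda$ be a lattice. We consider $\Q$-vector spaces $X=\oplus X(U)$ graded by the direct summands $U\subset\Lambda$, with the tensor product
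$$(X\otimes X')(U)=\bigoplus_{U=U'\oplus U''}X(U')\otimes X'(U'').$$
Algebras, Lie coalgebras, exterior and symmetric powers are taken in this category.

A {\it letter} is a line in $\Lambda_\Q$, or equivalently a primitive vector up to sign. For a set $\Sigma$ of letters, let $A_\Sigma(U)$ be the part of degree ${\rm rk}\,U$ of the Orlik--Solomon algebra of the letters of $\Sigma$ lying in $U$. Then $A_\Sigma$ is a graded commutative algebra. For the set of all letters, $A_\Sigma(U)$ is the Steinberg module $\St(U)$.

Consider the bar complex of $A_\Sigma$ modulo shuffles, that is, its Harrison complex. Give a word of length $k$ in the component $U$ the degree $k-{\rm rk}\,U\le0$. The cycles of degree zero form a Lie coalgebra $L_\Sigma$. They are combinations of Lie words $[v_1|\cdots|v_k]$ with $v_i\in \Sigma$. We call $\Sigma$ {\it Koszul} if there is no homology in negative degrees. Equivalently, the cochain algebra $\wedge^\bullet L_\Sigma$ is a resolution of $A_\Sigma$. For the set of all letters we write $L$. Every $L_\Sigma$ is contained in $L$.

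For a letter $y\notin\Sigma$, let $\Sigma/y$ be the set of images of the lines of $\Sigma$ in $\Lambda/y$. For a summand $\overline U\subset\Lambda/y$ there is a projection
$$
\pi_y:\ \bigoplus_{W}L_\Sigma(W)\lra L_{\Sigma/y}(\overline U),
$$
where $W$ runs over the summands mapping isomorphically onto $\overline U$. Denote its kernel by $K_y(\overline U)$.

\begin{lemma}\label{add} Let $Y$ be a set of letters disjoint from $\Sigma$, such that every plane spanned by two letters of $Y$ contains a letter of $\Sigma$. Suppose that $\Sigma$ and all $\Sigma/y$, $y\in Y$, are Koszul, and that all $\pi_y$ are surjective. Then $\Sigma\cup Y$ is Koszul. Moreover $L_{\Sigma\cup Y}/L_\Sigma$ has a finite filtration, natural for inclusions of pairs $(\Sigma,Y)$, whose associated graded is the cofree Lie coalgebra on
\begin{equation}\label{gr}
\bigoplus_{y\in Y}\ y\cdot{\rm Sym}(K_y).
\end{equation}
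Here $y\cdot(-)$ moves the component $U/y$ to the component $U$.
\end{lemma}

{\bf Proof}. By deletion and restriction, the residues give an exact sequence of $A_\Sigma$-modules
$$0\lra A_\Sigma\lra A_{\Sigma\cup Y}\lra Q\lra0,\qquad Q=\oplus_y\, y\cdot A_{\Sigma/y}.$$
The associated graded algebra is the square zero extension $A_\Sigma\oplus Q$. Its Harrison homology is the sum of that of $A_\Sigma$ and the cofree Lie coalgebra on ${\rm Tor}^{A_\Sigma}(\Q,Q)$. To compute the summand of this Tor belonging to $y$, replace $A_\Sigma$ and $A_{\Sigma/y}$ by their resolutions and filter by word length. We get Tor for the map of exterior algebras induced by the surjection $\pi_y$. It equals ${\rm Sym}(K_y)$ and lies in degree zero. So both spectral sequences degenerate. The lemma is proved.

\medskip
{\bf 2. Simplices}. A {\it simplex} in a lattice $U$ of rank $k$ is an affine basis $(z_0,\dots,z_k)$, taken up to translation. Its {\it edges} are all the $z_i-z_j$. Let $F(U)$ be spanned by symbols $C(z_0,\dots,z_k)$, modulo cyclic symmetry and the shuffle relations in $z_1,\dots,z_k$. It is a projective $\Q[GL(U)]$-module. The formula
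\begin{equation}\label{cob}
\delta C(z_0,\dots,z_k)=\sum_{\rm cyclic}\ \sum_{i=1}^{k-1}C(z_0,\dots,z_i)\wedge C(z_0,z_{i+1},\dots,z_k)
\end{equation}
makes $F$ a Lie coalgebra, and iterating $\delta$ gives a morphism $F\to L$. Let $J$ be its kernel.

A simplex is determined by its successive edges $u_0,\dots,u_k$, whose sum is zero. Summing over the shuffles of $u_1,\dots,u_r$ with $u_{r+1},\dots,u_k$ gives an element of $J$, which we call a {\it dual shuffle}. The cochain complex of $F$ modulo dual shuffles is the modular complex. Goncharov proved that in rank $\le4$ it is quasi-isomorphic to the Voronoi complex, so that it resolves $\St$; see [G1], [G2] for rank $\le3$ and [G3] for rank $4$. In our terms:
\begin{equation}\label{gon}
\mbox{\it in rank at most four, $J$ is spanned by the dual shuffles.}
\end{equation}

\begin{theorem}\label{five} In rank at most five, $\wedge^\bullet L$ is a resolution of $\St$, and $F\to L$ is surjective.
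\end{theorem}

{\bf Proof}. A {\it strip} is a set of letters $S_n=\{v:|\theta(v)|\le n\}$, where $\theta\in\Lambda^*$ and $n\ge0$. We prove two statements by induction on $m={\rm rk}\,\Lambda\le5$.

(a) Every strip $S$ is Koszul.

(b) Every element of $L_S$ is a combination of simplices. If $m\le4$, they can be chosen with all edges in $S$.

The set of all letters is an increasing union of strips with $\theta\ne0$, so assume $\theta\ne0$. Then $S_0$ lies in a hyperplane, and is covered by the induction.

{\bf Step 1}. Take $\Sigma=S_{n-1}$ and $Y=\{\theta=n\}$. Every vector of $\Lambda/y$ has a lift with $0\le\theta<n$. So $\Sigma/y$ consists of all letters. Lifting the vertices in this way, we also see that every simplex in a summand of $\Lambda/y$ lifts to one with edges in $S_{n-1}$. By (b) in lower rank, $\pi_y$ is surjective. Lemma \ref{add} now gives (a).

{\bf Step 2}. For a primitive $\gamma\in\Lambda^*$ put
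$$
\Psi(r;\alpha,\beta)=\{\gamma=0,\ |\theta|\le r\}\ \cup\ \{\gamma=1,\ \alpha\le\theta\le\beta\}.
$$
If $\beta-\alpha\le2r+1$, then Lemma \ref{add} applies to $\Sigma=\Psi(r;\alpha,\beta-1)$ and $Y=\{\gamma=1,\theta=\beta\}$, so that $\Psi(r;\alpha,\beta)$ is Koszul. To see this, use induction on $\beta$ and identify $\Lambda/y$ with $\ker\gamma$. Then $\Sigma/y$ is the strip $|\theta|\le N$, where $N=\max(r,\beta-\alpha)$. Translate a simplex with edges in this strip so that its vertices satisfy $0\le\theta\le N$, and subtract $y$ from the vertices with $\theta>r$. The result is a lift with edges in $\Sigma$. Hence $\pi_y$ is surjective.

Next let $\Sigma$ be a strip in $\ker\gamma$, and let $Y\subset\{\gamma=1\}$ be such that the lines through all its differences belong to $\Sigma$. Then $K_y=0$. So $L_{\Sigma\cup Y}(\Lambda)$ is identified with the space of Lie words $[y_1|\cdots|y_m]$, $y_i\in Y$. Such a word is, up to sign, the leading term of $C(0,y_1,\dots,y_m)$. In particular:

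$(*)$ If $\Sigma'$ is $\Psi(n;0,n)$ or $\{|\gamma|\le1\}$, then $L_{\Sigma'}(\Lambda)$ is spanned by simplices with edges in $\Sigma'$.

{\bf Step 3}. Return to the pair of Step 1. By (b) in lower rank and (\ref{gon}), $K_y$ is spanned by two kinds of elements: differences of two lifts of one simplex, and one lift of each dual shuffle. Here all simplices are lifted with edges in $S_{n-1}$.

Call $\xi\in K_y(U/y)$ {\it good} if, for some $\gamma\in U^*$ with $\gamma(y)=1$, all letters of $\xi$ lie in $\Psi(n-1;0,n-1)$.

A difference of two lifts is good. Let their vertices be $z_i$ and $z_i-c_iy$. Then $|c_i-c_j|\le1$, so we may assume $c_i\in\{0,1\}$. If $c_i=1$ and $c_j=0$, then $0<\theta(z_i-z_j)<n$. So we can take $\gamma(z_i-z_j)=c_i-c_j$.

A dual shuffle of rank $k\le3$ has a good lift. Lift $u_0,\dots,u_k$ to vectors with sum zero and with $\sum\theta(u_i)^2$ minimal. The numbers $\theta(u_i)$ then differ by at most $n$. So a sum of $r$ of them has absolute value at most $nr(k+1-r)/(k+1)\le n$. Define $\gamma$ by $\gamma(u_i)=0$, $\gamma(y)=1$. The simplices of the dual shuffle lie in the strip $|\theta|\le n$ of $\ker\gamma$, and we lift them as in Step 2.

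{\bf Step 4}. The associated graded of $L_{S_n}(\Lambda)/L_{S_{n-1}}(\Lambda)$ is spanned by Lie words in monomials $y_i\,\xi_{i1}\cdots \xi_{ir_i}$, where the $\xi_{ij}$ are the generators of Step 3. By induction on $n$ and on the filtration, it suffices to show that each such word is the leading term of an element of $L_{S_n}$ satisfying (b).

Suppose that all $\xi_{ij}$ are good. If $\xi_{ij}$ lies in the component $U_{ij}/y_i$, then $\Lambda=\oplus_i U_i$ with $U_i/y_i=\oplus_jU_{ij}/y_i$. So the functionals attached to the $\xi_{ij}$ extend to one $\gamma\in\Lambda^*$ with all $\gamma(y_i)=1$. By Step 2 and the naturality in Lemma \ref{add}, our word is the leading term of an element with letters in $\Psi(n-1;0,n)$. This set is contained in $\Psi(n;0,n)\subset S_n$, and $(*)$ applies.

Otherwise $m=5$ and the word is $y\xi$, where $\xi$ lifts a dual shuffle of rank four. Define $\gamma$ on $\Lambda/y$ by $\gamma(u_0)=1$, $\gamma(u_1)=-1$ and $\gamma(u_i)=0$ for $i>1$. The letters of $\xi$ lie in $\Sigma=\Psi(n-1;1-n,n-1)$, which is Koszul by Step 2. The set $\Sigma/y$ is the strip $|\gamma|\le1$, and its simplices lift as in Step 1. So Lemma \ref{add} applies to $(\Sigma,\{y\})$. Hence $y\xi$ is the leading term of an element of $L_{S_n}$ with letters in $\{|\gamma|\le1\}$, and $(*)$ applies again. The theorem is proved.

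\section{Cohomology of the modular varieties}

{\bf 1. Franke's spectral sequence}. Put $M(\Lambda)=\Q[{\rm Hom}(\Lambda,\mu_p)]$. It is the sum of the trivial module and the module $M'(\Lambda)$ induced from $\Gamma_1(n;p)$, where $n={\rm rk}\,\Lambda$. Also $M(U\oplus U')=M(U)\otimes M(U')$. We extend scalars to $\C$ when convenient. Borel--Serre duality gives
$$
H_j\bigl(GL_n(\Z),\St\otimes M\otimes S^k\Lambda\bigr)=H^{\binom n2-j}\bigl(GL_n(\Z),M\otimes S^k\Lambda\otimes{\det}^{n-1}\bigr).
$$
For $k=0$ denote this group by $\bH_j(n)$.

Franke's spectral sequence ([F], Theorems 18 and 19) converges to these groups and respects cuspidal support. Its first page is a sum over the following data:

i) a partition of $\{0,\dots,n-2,n-1+k\}$ into blocks $B_1,\dots,B_r$ of sizes $n_i$, with one fixed numbering for which the means of the blocks do not decrease;

ii) discrete automorphic representations $\pi_i$ of $GL_{n_i}$, trivial on the positive real scalars, whose infinitesimal characters are translates of the $B_i$.

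The partition gives a Kostant module $\otimes E_i$ of the Levi subgroup. The datum contributes the $GL_n(\widehat\Z)$-invariants of $(\pi_{1,f}\times\cdots\times\pi_{r,f})\otimes M$, tensored with $\otimes_iH^{q_i}(\mathfrak{sl}_{n_i},O(n_i);\pi_{i,\infty}\otimes E_i)$. It lies in the degree
$$
j=I+\sum j_i,\qquad j_i=\tbinom{n_i}2-q_i,
$$
where $I$ counts the pairs $a>b$ with $a$ in an earlier block than $b$. If $B_i=\{a,\dots,a+d-1\}$ and the earlier blocks have total size $s$, then $E_i=\det^{a+s+d-1}$.

\begin{proposition}\label{fr}
a) $\bH_j(n)=0$ for $n\le2$, $j>0$. Further, $\bH_2(3)=0$ and $\dim\bH_3(3)=2$.

b) $\bH_j(4)=0$ for $j>3$, and $\dim\bH_3(4)\le p+1+s_4$.

c) $\dim\bH_4(5)=\dim H^6(\Gamma_1(5;p),\Q)=h(p)$. For $j>4$ the space $\bH_j(5)$ is two-dimensional if $j=5,10$, and zero otherwise.

d) With $Z=(1+t+t^2)^{-1}$ one has
$$\sum_{n,j}(-t)^n(-1)^j\dim\bH_j(n)\equiv Z^2(1-s_1t+s_2t^2-s_4t^4)\pmod{t^6}.$$

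e) $H_j(GL_3(\Z),\St\otimes M\otimes S^2\Lambda)=0$ for $j>0$.
\end{proposition}

{\bf Proof}. The invariants of the unipotent radical in $M$ are $\C\oplus\bigoplus_iM'(\Z^{n_i})$. So at most one $\pi_i$ is ramified. By the description of the discrete spectrum [MW], a ramified $\pi_i$ must be cuspidal of conductor $p$. The space of finite invariants then has dimension one. If no $\pi_i$ is ramified, it has dimension $r+1$. There are no algebraic cuspidal representations of level one, rank $>1$ and motivic weight $\le4$ ([CL], Theorem F). So every unramified $\pi_i$ is a trivial representation $1_d$, and its block is an interval.

The block of a cuspidal representation of rank $d$ is symmetric about its mean. For $d=1,\dots,5$ its classes have
$$j_i=0;\qquad 0;\qquad 1,0;\qquad 2,1;\qquad 4,3,3,2.$$
For odd $d$ one needs in addition that $-1$ act trivially on $\pi_{i,\infty}\otimes E_i$.

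The classes of $1_d$ come from $H^*(SU(d)/SO(d))$. For $d=2,3,4,5$ this is the exterior algebra on classes of degrees $2$; $5$; $4,5$; $5,9$. The group $O(d)$ acts by the determinant on the generator of even degree.

Suppose first that all blocks are intervals. Then $I=0$ and $E_i=\det^{d-1}$ on $O(d)$. So for $d=1,\dots,5$ the classes of $1_d$ have
\begin{equation}\label{triv}
j_i=0;\qquad -1;\qquad 3,-2;\qquad 2,-3;\qquad 10,5,1,-4.
\end{equation}
There are $s_1$ ramified representations of rank one and $s_2$ of rank two.

Now let $k=0$, $n\le5$, and suppose that the ramified block is not an interval. A trivial representation of odd rank contributes only if its $E_i$ is an even power of $\det$. This rules out the blocks $\{a,a+2\}$, $\{0,4\}$ and $\{0,2,4\}$. It also rules out $\{a,a+3\}$ with two singletons inside. Two cases remain.

A form of weight four on $\{a,a+3\}$, with $1_2$ inside, has $I=2$. The module of $1_2$ is an even power of $\det$, so $j=3$.

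A representation on $\{0,1,3,4\}$, with $1_1$ inside, has $I=2$ and $j=4,3$. There are $h_4(p)$ of these.

This list gives a), since $\bH_3(3)=M^{GL_3(\Z)}$, and it gives the vanishing statements in b) and c). For $n=5$ the terms with $j=4$ belong to the representations counted by $h(p)$. Each of their cuspidal supports occurs in just one datum, so they survive. They are ramified, so they come from $M'$. The terms with $j=5,10$ have no neighbours with the same cuspidal support. This proves c).

For $n=4$ the terms with $j=3$ have total dimension $2(3+s_1)+s_4=p+3+s_4$. The two-dimensional term of $1_4$ with $j=2$ consists of invariant forms of level one. These are closed, and they are exact because $H^4(SL_4(\Z),\Q)=0$ [LS]. So this term is killed from the degree $j=3$. This proves b).

For d), view a datum as a sequence of minimal intervals that are unions of blocks. By (\ref{triv}), the unramified intervals have the generating function $u=-t-t^2$. Cuspidal blocks of rank $\ge3$ have Euler characteristic zero, so the ramified intervals have the generating function $v=-s_1t+s_2t^2-s_4t^4$. Since $Z=1/(1-u)$, the total is $Z+Z^2u+Z^2v=Z^2(1+v)$.

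In e) we partition $\{0,1,4\}$. The only partition with $I>0$ is $\{1\},\{0,4\}$. Its first block would need an odd character, so both blocks would be ramified. All other data have $j\le0$. The proposition is proved.

\medskip
{\bf Remark}. The coefficient of $t^4$ in d) gives $\chi(\Gamma_1(4;p),\det)=-(p^2-1)/12-(p-1)$. This agrees with Horozov's computation from torsion elements [H].

\medskip
{\bf 2. The coinvariants of $L$}. Put $W=\bH_3(3)=M^{GL_3(\Z)}$.

\begin{lemma}\label{prod} For $k=1,2$ the product $W\otimes\bH_0(k)\to\bH_3(3+k)$ is injective.
\end{lemma}

{\bf Proof}. We use the coproduct on Steinberg homology, as in [AMP]. It comes from the map $\St(\Lambda)\to\oplus_U\St(U)\otimes\St(\Lambda/U)$, which sends a monomial to the sum of its splittings over the subspaces $U$ spanned by some of its letters.

First take $U$ of rank $3$, with the projection $M(\Lambda)\to M(\Lambda/U)$ killing the homomorphisms that are nontrivial on $U$. Then take $U$ of rank $k$, with the restriction $M(\Lambda)\to M(U)$. We get two maps
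$$\bH_3(3+k)\lra H_3(GL_3(\Z),\St)\otimes\bH_0(k)=\bH_0(k).$$
Apply them to a product $wb$ attached to $\Lambda=U_1\oplus U_2$. Only subspaces $U=(U\cap U_1)\oplus(U\cap U_2)$ occur. Unless $U=U_1$, respectively $U=U_2$, the class in $H_3(GL_3(\Z),\St)$ comes from a proper Levi subgroup. It vanishes, since such a subgroup has virtual cohomological dimension $\le1$. So the two images are $\pm w(1)\,b$ and $\pm\deg(w)\,b$, where $w(1)$ is the coefficient of the trivial homomorphism in $w$. These two functionals form a basis of $W^*$. The lemma is proved.

\medskip
The spaces $D_m=(L(\Z^m)\otimes M)_{GL_m(\Z)}$ form a graded Lie coalgebra. We have $\dim D_1=(p+1)/2$.

\begin{proposition}\label{formal} a) The kernel of the cobracket on $D_m$ is zero for $m=2,3$. It has dimension at most $s_4$ for $m=4$, and exactly $h(p)$ for $m=5$.

b) $\prod_{m\le5}(1-t^m)^{\dim D_m}\equiv(1-t)^2(1-s_1t+s_2t^2-s_4t^4)\pmod{t^6}$.
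\end{proposition}

{\bf Proof}. Put $D_m^{(b)}=H_b(GL_m(\Z),L\otimes M)$. By Theorem \ref{five}, for $n\le5$ there is a spectral sequence converging to $\bH_*(n)$. Its first page is the free graded commutative algebra on the $D^{(b)}_m$. A product of $a$ factors of total homological degree $b$ lies in the degree $j=n-a+b$. The row $b=0$ is the cochain complex of $D$.

In ranks $1$ and $2$ the module $L$ is projective. So for $m=2,3$ the kernel of the cobracket is $\bH_{m-1}(m)=0$. Moreover $D_3^{(1)}=W$, and $D_3^{(b)}=0$ for $b>1$.

For $n=4$ the terms with $b>0$ are $D_4^{(b)}$ and $W\otimes D_1$. By Lemma \ref{prod}, no differential hits the latter. So $D_4^{(b)}=\bH_{3+b}(4)=0$ for $b>0$, and the kernel of the cobracket on $D_4$ is $\bH_3(4)/(W\otimes D_1)$. Its dimension is at most $s_4$.

For $n=5$ the terms with $b>0$ are $D_5^{(b)}$, $W\otimes D_2$ and $W\otimes\wedge^2D_1$. The differential between the last two is injective, with cokernel $W\otimes\bH_0(2)$. By Lemma \ref{prod}, no differential hits this cokernel. So the kernel of the cobracket on $D_5$ is $\bH_4(5)$, and $D_5^{(b)}=\bH_{4+b}(5)$ for $b>0$. This proves a).

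The series in Proposition \ref{fr} d) equals $\prod(1-t^m)^{\chi_m}$, where $\chi_m=\sum_b(-1)^b\dim D_m^{(b)}$. We have found that $\chi_3=\dim D_3-2$, and that $\chi_m=\dim D_m$ for the other $m\le5$. Since $Z=(1-t)/(1-t^3)$, we get b). The proposition is proved.

\section{Weight four}

{\bf 1. Motivic correlators}. We recall some facts from [G3] and [GR]. For $a_i\in\overline\Q$ the correlator $\Cor(a_0,\dots,a_w)$ is an element of weight $w$ in the motivic Lie coalgebra. Correlators satisfy cyclic symmetry, the shuffle relations and formula (\ref{cob}). One has $\Cor(a,b)=\log(a-b)$, where $\log0=0$. For $w\ge2$ they are invariant under affine maps, and under the multilinear substitution
\begin{equation}\label{inv}
[0]\mapsto-[0],\qquad[a]\mapsto[a^{-1}]-[0].
\end{equation}
The depth of a correlator is the number of its nonzero entries minus one. The correlators with entries in $\mu_p\cup\{0\}$ span $\cC$ and give its depth filtration. By (\ref{inv}), complex conjugation acts on $\cC_{w,m}$ by $(-1)^{w-m}$.

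For $x\in{\rm Hom}(\Lambda,\overline\Q^*)$ put $\cor_xC(z_0,\dots,z_k)=\Cor(x(z_0),\dots,x(z_k))$. This is compatible with cobrackets modulo the elements $\log x(z)$. Those vanish at roots of unity, so we get a morphism of Lie coalgebras $\cor:\oplus_m(F(\Z^m)\otimes M)_{GL_m(\Z)}\to\cC$. It maps onto every $\cC_{m,m}$.

Malkin's second shuffle relations [Ma] have the following form. If $\rho$ is a dual shuffle, then for all $x\ne1$ the element $\cor_x\rho$ is given by one and the same combination of correlators of lower depth. The nonzero entries of each of them are the values of $x$ at the vertices of a simplex in a summand of $\Lambda$.

For $m\le4$ put $D_{w,m}=(L(\Lambda)\otimes M\otimes S^{w-m}\Lambda)_{GL(\Lambda)}$, where $\Lambda=\Z^m$. Thus $D_{m,m}=D_m$. By (\ref{gon}), this is the dihedral Lie coalgebra without distribution relations. By [G], Theorems 1.9 and 1.13, there is a surjection of Lie coalgebras $\nu:D_{w,m}\to\cC_{w,m}$, which on the diagonal is induced by $\cor$.

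Let $\{a\}_k\in D_{k,1}$ be the class of $[v]\otimes[x]\otimes v^{k-1}$, where $a=x(v)$. Its image is a fixed nonzero multiple of ${\rm Li}_k(a)$. We denote this multiple by $\ell_k(a)$, for any $a\in\overline\Q^*$. In weights $\le3$ the kernel of $\nu$ in depth one is spanned by
$$\epsilon_1=\{1\}_1,\qquad\epsilon_3=\{1\}_3-p^2\sum_{a\in\mu_p}\{a\}_3 .$$
Let $e_1\in D_{1,1}^*$ be the coefficient of $\{1\}_1$, and let $e_3\in D_{3,1}^*$ be equal to $1$ on every $\{a\}_3$. Then $e_i(\epsilon_i)\ne0$.

The cokernel of $\delta:D_{w,2}\to\wedge^2D_{\bullet,1}$ is the space of modular symbols
$${\cal S}_w=(\St(U)\otimes S^{w-2}U\otimes M(U))_{GL(U)},\qquad U=\Z^2.$$
The functionals $e_1\wedge g$, for any $g$, and $e_3\wedge g$, for $g$ of weight one, are boundary functionals on ${\cal S}_w$. Indeed, on $[v][v']\otimes P\otimes[x]$ they have the form $\Phi_v-\Phi_{v'}$. In the first case $\Phi_v$ is zero unless $x(v)=1$, and then it is $g$ evaluated on the images of $P$ and $x$ in rank one. In the second case $\Phi_v$ is, up to sign, $g(\{x(v)\}_1)$ times the image of $P$ in $S^2(U/v)=\Q$. In particular these functionals kill the cuspidal modular symbols.

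Finally, the terms of (\ref{cob}) with a factor of rank one add up to
\begin{equation}\label{one}
\sum_iC(z_0,\dots,\widehat z_i,\dots,z_k)\otimes\bigl([z_{i+1}-z_i]-[z_i-z_{i-1}]\bigr).
\end{equation}
Deleting either of two equal adjacent entries gives the same word. So contraction with $e_1$ kills $\delta D_m$ for $m\le5$, and these cobrackets lie in the exterior square of $\ker e_1\oplus D_2\oplus D_3\oplus D_4$. Together with Proposition \ref{formal} a), this shows that $D_m\to\cC_{m,m}$ is bijective for $m=2,3$. It also shows that the kernel of $D_4\to\cC_{4,4}$ is killed by $\delta$.

\medskip
{\bf 2. The terms of lower depth}. Let $F^\pm$ be the eigenspaces of $-1\in GL(U)$, and let a subscript denote the rank. Then $F^-\subset J$ and $J_2=F_2^-$. Call $x\in{\rm Hom}(\Lambda,\Q^*)$ {\it general} if its coordinates and the finitely many numbers $1-x(v)$ under consideration are multiplicatively independent. Such $x$ exist. The corresponding $\ell_k(x(v))$ are then linearly independent, as their iterated cobrackets show.

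\begin{lemma}\label{lam} For $\rho\in J_2$ or $\rho\in J_3^+$, of rank $k$, there is a unique finite formal sum $\lambda(\rho)=\sum c_v\,v^{k-1}$ over letters such that $\cor_x\rho=\sum c_v\ell_k(x(v))$ for all $x\ne1$. The functional $\mu(\rho)=\sum c_v$ is nonzero on $J_3^+$.
\end{lemma}

{\bf Proof}. Apply (\ref{gon}) and Malkin's relations. If $\rho\in J^+_k$, then $\cor_x\rho=\cor_{x^{-1}}\rho$. By (\ref{inv}), averaging the two expressions leaves only terms of depth $\le k-2$. Correlators of depth one are multiples of classical polylogarithms. This gives existence, and a general $x$ gives uniqueness.

Let $\rho$ be the even part of the dual shuffle of $u_1$ with $u_2,u_3$. Take $x(u_0)=t$, $x(u_1)=t^{-1}$, $x(u_2)=x(u_3)=1$. Then
$$\cor_x\rho=\Cor(t,1,1,1)+\Cor(t,t,1,1)+\Cor(t,t,t,1)=\Cor(1,1,0,0)=\pm\zeta(3).$$
For suitable $t\in\Q$ the finitely many elements $\ell_3(t^n)$, $n\ge0$, that occur are linearly independent. So the sum of the $c_v$ with $x(v)=t^{\pm n}$ is zero for $n>0$ and nonzero for $n=0$. The lemma is proved.

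\medskip
Now let $\Lambda=\Z^4$ and $\Gamma=GL(\Lambda)$. In the resolution $\wedge^\bullet L$ of $\St(\Lambda)$, replace $L_k$ by the complex $J_k^+\to F_k^+$ for $k=3,4$. The new resolution has projective terms in the degrees $\le2$. In the degrees $4$ and $3$ it is
$$J_4^+\lra F_4^+\oplus(J_3^+\otimes F_1),\qquad\rho\mapsto(\rho,\delta_{3,1}\rho).$$
So $\bH_3(4)$ is computed by its coinvariants with coefficients in $M$. A class is represented by a pair $(z,\kappa)$ such that
$$\delta z=\kappa+\delta^{--}z,$$
where $\delta^{--}$ is the component of the cobracket in $\wedge^2F_2^-$. Put $\lambda([v])=v^0$ in rank one, and set
$$\widetilde\phi(z,\kappa)=(\lambda\wedge\lambda)(\kappa+\delta^{--}z).$$
Composing with $v^a\wedge v'^{\,b}\mapsto[v][v']\otimes v^av'^{\,b}$, we get a $\Gamma$-map $\phi$ from the term of degree $3$ to
$$\bigoplus_{{\rm rk}\,U=2}X(U),\qquad X(U)=\St(U)\otimes S^2U.$$

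This map is a cocycle. Indeed, let $\rho\in J_4^+$. By the proof of Lemma \ref{lam}, $\cor_x\rho$ is a fixed combination of correlators of depth $\le2$. Modulo the elements $\log x(z)$, their cobrackets are given by the cobracket of $D_{4,2}$, that is, by the three term relations of $X(U)$. On the other hand $\delta\cor_x\rho$ is the value at $x$ of $\widetilde\phi(\rho,\delta_{3,1}\rho)$. A general $x$ now shows that $\phi(\rho,\delta_{3,1}\rho)=0$. So $\phi$ induces a map $\phi:\bH_3(4)\to{\cal S}_4$.

There is a second cocycle $\beta$, with values in $\oplus_{{\rm rk}\,U'=3}\Q$. It is zero on $F_4^+$. For $\rho\in J^+(U')$ it sends $\rho\otimes[v]$ to $\mu(\rho)$ in the component $U'$. It is a cocycle by (\ref{one}). With the projection $M\to M(\Lambda/U')$ it induces a map $\beta:\bH_3(4)\to D_1$.

The identity of Lemma \ref{lam} can fail only at $x=1$, where its left side is zero. Since $\ell_2(1)=0$, we get
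\begin{equation}\label{key}
\delta\,\cor(z)=(\nu\wedge\nu)\bigl(\widetilde\phi(z,\kappa)-\{1\}_3\wedge\beta(z,\kappa)\bigr).
\end{equation}

\medskip
{\bf 3. Eisenstein classes}.

\begin{proposition}\label{eis} There is a subspace ${\cal E}\subset\bH_3(4)\otimes\C$ of dimension $s_4$ such that $\beta({\cal E})=0$, and $\phi$ maps ${\cal E}$ injectively to the cuspidal modular symbols.
\end{proposition}

{\bf Proof}. For a subgroup $P\subset\Gamma$ and a $P$-module $X$, duality gives
$${\rm Ext}^3_\Gamma(\St,{\rm ind}_P^\Gamma X)=H_3(P,X\otimes\det).$$
Such a class acts on $\bH_3(4)=H^3(\Gamma,M\otimes\det)$ by restriction to $P$ followed by the cap product. This applies to $\beta$, with $P$ the stabilizer of $U'$. It also applies to $\phi$, with
$$P=(G\times G')\ltimes N,\qquad G=GL(U),\quad G'=GL(\Lambda/U),\quad N={\rm Hom}(\Lambda/U,U).$$

Compute $H_3(P,X(U)\otimes\det)$ from $H_*(N)=\wedge^*N$. The element $-1\in G'$ kills the odd exterior powers, and $G\times G'$ has no rational homology in degree $3$. Splitting $\wedge^2N$ into its two components, we get
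\begin{equation}\label{two}
H_1(G,X(U)\otimes S^2U\otimes\det)\ \oplus\ \Bigl(H_0(G,X(U))\otimes H_1(G',S^2\otimes\det)\Bigr).
\end{equation}
The first summand equals $(S^2U\otimes S^2U)^G$, which is a line. The cap product with its generator is the duality isomorphism
\begin{equation}\label{pd}
H^1(G,M(U)\otimes S^2U\otimes\det)\lra{\cal S}_4.
\end{equation}
The second summand pairs only with $G$-invariant vectors of $M(U)$. So it acts by zero on the nontrivial eigenspaces of ${\rm Aut}(\mu_p)$.

The component $c$ of $\phi$ in the first summand is nonzero. To see this, take $\rho\in J_3^+$ with $\mu(\rho)\ne0$, and take $b\neq 0$ in a nontrivial eigenspace of $D_1$. The shuffle relations give $(F_3)_{GL_3(\Z)}=0$. So $(0,\rho\otimes[1]\otimes b)$ is a cycle. Its image under $\phi$ is $\mu(\rho)\{1\}_3\wedge b$, on which some functional $e_3\wedge g$ is nonzero.

Let $f$ be a cuspidal eigenform of weight four on $\Gamma_1(p)$. It gives a class $\omega_f$ in the source of (\ref{pd}), and hence, using the first component of $H^2(N)$, a class in $H^3(P,M\otimes\det)$. Form the Eisenstein series of this class, as in Harder's method. The inducing representation is $\pi_f\times1_2$ with no twist, because $H^2(N)$ is the middle cohomology of $N$. Eisenstein series of discrete data are holomorphic on the unitary axis. So we obtain a closed form, and a class $E_f\in H^3(\Gamma,M\otimes\det)$. Its restriction to a parabolic subgroup is represented by its constant term.

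The representation $\pi_f$ is ramified at $p$. The constant term along the stabilizer of $U'$ has $\pi_f$ in the cuspidal support of the factor $GL(U')$. This factor acts trivially on $M(\Lambda/U')$, so the projection to $M(\Lambda/U')$ kills the constant term. Hence $\beta(E_f)=0$.

The constant term along $P$ is $\omega_f$ plus a term in which $\pi_f$ belongs to the factor $G'$. For the same reason, the map $M\to M(U)$ kills the second term. It multiplies the first by $p^2$. So $\phi(E_f)$ is $cp^2$ times the image of $\omega_f$ under (\ref{pd}). We let ${\cal E}$ be the span of the $E_f$. The proposition is proved.

\begin{theorem}\label{four} The map $D_4\to\cC_{4,4}$ is an isomorphism.
\end{theorem}

{\bf Proof}. Its kernel lies in $\ker\delta$, which has dimension at most $s_4$. The map $(z,\kappa)\mapsto z$ sends ${\cal E}$ to $\ker\delta$. So it suffices to show that ${\cal E}\to\cC_{4,4}\otimes\C$ is injective.

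Suppose that $(z,\kappa)\in{\cal E}$ and that $\cor(z)$ has depth $\le3$. Since $z$ comes from $F^+$, the element $\cor(z)$ is fixed by complex conjugation. So it has depth $\le2$, and its cobracket comes from $\delta D_{4,2}$. Formula (\ref{key}) then gives
$$\phi(z,\kappa)=\epsilon_1\wedge a+\epsilon_3\wedge b\quad\mbox{in }{\cal S}_4,\qquad a\in D_{3,1},\quad b\in\ker e_1.$$
The left side is cuspidal. Applying $e_3\wedge g$ for all $g$ with $g(\epsilon_1)=0$, we get $b=0$. Applying the functionals $e_1\wedge g$, we then get $a=0$. So $\phi(z,\kappa)=0$, and the class of $(z,\kappa)$ is zero. The theorem is proved.

\section{Weight five}

\begin{lemma}\label{53} The second cohomology of the Lie coalgebra $\cC_{\bullet,\bullet}$ vanishes in weight $5$ and depth $3$. The dimension of $\cC_{5,3}$ is a polynomial in $p\ge5$.
\end{lemma}

{\bf Proof}. The kernel of the cobracket on $D_{w,2}$ is $(M\otimes S^{w-2}\otimes\det)^{GL_2(\Z)}=0$. By Proposition \ref{fr} e), $D_{\bullet,\bullet}$ has $H^1=H^2=0$ in the bidegree $(5,3)$.

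The functionals $e_1\wedge g$ and $e_3\wedge g$ kill $\delta D_{w,2}$ for $w\le4$. So in the dual Lie algebra, $e_1$ and $e_3$ commute with the elements of depth one as long as the total weight is $\le4$. The elements of depth two are sums of brackets. Hence the brackets with $e_1$ and $e_3$ vanish in the bidegree $(5,3)$ too.

Therefore, in all the bidegrees that enter the cochain complex of bidegree $(5,3)$, the Lie coalgebra $D_{\bullet,\bullet}$ is the direct sum of $\Q\epsilon_1\oplus\Q\epsilon_3$ and a subcoalgebra on which $\nu$ is injective in depth one. There are no primitive elements of higher depth, so this subcoalgebra maps isomorphically onto $\cC_{\bullet,\bullet}$. The first claim follows, and $\cC_{5,3}=D_{5,3}$.

By Proposition \ref{fr} e), the Euler characteristic of the cochain complex of $D_{\bullet,\bullet}$ in the bidegree $(5,3)$ is, up to sign, that of $GL_3(\Z)$ with coefficients in $M\otimes S^2$. The latter is a fixed linear combination of traces of elements of finite order. So are the dimensions of $D_{w,1}$ and $D_{w,2}$. For $p\ge5$ the trace of such an element on $M$ is a fixed power of $p$. The lemma is proved.

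\begin{theorem}\label{55} The cobracket is injective on $\cC_{5,5}$, and $\dim\cC_{5,5}=\dim D_5-h(p)$.
\end{theorem}

{\bf Proof}. Represent a primitive element of $\cC_{5,5}$ by an element $\xi\in\cC$ fixed by complex conjugation. Then $\delta\xi$ has depth $\le4$, and hence $\le3$ by parity. By Lemma \ref{53} there is $\xi'$ of depth $\le3$, which we may take fixed by conjugation, such that $\delta(\xi-\xi')$ has depth $\le2$. By parity again it has depth $\le1$, so it is zero. Thus $\xi-\xi'$ lies in $K_9(\Q(\mu_p))_\Q$, which is spanned by elements of depth one ([G], Theorem 1.10). So $\xi$ vanishes in $\cC_{5,5}$.

The space $\cC_{5,5}$ is spanned by the images of simplices. By Theorem \ref{five}, so is $D_5$. Hence $\delta\cC_{5,5}=(\nu\wedge\nu)\,\delta D_5$. By Theorem \ref{four} and the remark following (\ref{one}), the map $\nu\wedge\nu$ is injective on $\delta D_5$. It remains to apply Proposition \ref{formal} a). The theorem is proved.

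\section{Cusp forms of prime conductor}

{\bf 1. Self-dual representations}. Passing to the contragredient permutes the representations counted by $h(p)$. So the parity of $h(p)$ is that of the number of self-dual ones.

\begin{lemma}\label{selfdual} a) If $p\equiv3\pmod4$, none of the representations counted by $h(p)$ is self-dual.

b) Let $p\equiv1\pmod4$ and $K=\Q(\sqrt p)$. The number of self-dual representations counted by $h_4(p)$ is zero for $p=5$. For $p>5$ it is
\begin{equation}\label{hilb}
\tfrac32\,\zeta_K(-1)-\tfrac18\,{\rm cl}(-4p),
\end{equation}
where ${\rm cl}(-4p)$ is the class number of $\Q(\sqrt{-p})$.
\end{lemma}

{\bf Proof}. Let $\pi$ be self-dual. Its archimedean parameter is not symplectic. So $\pi$ is of orthogonal type, and all its local parameters are orthogonal ([A], Theorems 1.4.1 and 1.4.2).

A parameter of conductor $p$ with unramified determinant has monodromy of rank one. This is impossible in an orthogonal group. So the central character of $\pi$ is the quadratic character modulo $p$. It is even, which proves a).

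In b), a representation of $GL_4$ of orthogonal type with this central character is the Asai transfer ${\rm As}(\sigma)$ of a cuspidal representation $\sigma$ of $GL_2$ over $K$; see [AR] and [K]. The transfer is compatible with the local parameters. The archimedean condition says that $\sigma$ has weights $2$ and $4$, and we fix their order.

The base change $\sigma\boxtimes\sigma'$ of $\pi$ to $K$ is unramified at all finite places. So every inertia group acts by scalars in the parameter of $\sigma$, and there is no monodromy. Hence some twist of $\sigma$ is unramified.

The narrow class number of $K$ is odd. So the idele class group of $K$ modulo $\widehat{\cal O}^*_K$ has a single element of order two, the class of $-1$ at one real place. The central character is trivial on it because the weights are even. It is therefore the square of an unramified character.

Thus $\pi$ is a twist of ${\rm As}(\sigma_0)$, where $\sigma_0$ has level one, trivial central character and weights $(2,4)$. In the parameter of ${\rm As}(\sigma_0)$, the inertia group at $p$ acts through the interchange of the factors of $\C^2\otimes\C^2$. So ${\rm As}(\sigma_0)$ has conductor $p$, and the twist is trivial.

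Conversely, such a $\sigma_0$ is not dihedral, since $K$ has no quadratic extension unramified at all finite places. It is not a twist of its conjugate, since its weights differ. So ${\rm As}(\sigma_0)$ is cuspidal [R]. The transfer determines the adjoint lift of $\sigma_0$. This determines $\sigma_0$ up to an unramified quadratic twist, and hence uniquely.

It remains to count the $\sigma_0$. By the Jacquet--Langlands correspondence, we may work on the definite quaternion algebra over $K$ that is unramified at all finite places, with coefficients in the three-dimensional representation of $SO(3)$. For $p>5$, Eichler's trace formula gives the rotations of orders $1,2,3$ the masses $\zeta_K(-1)/2$, ${\rm cl}(-4p)/8$ and ${\rm cl}(-3p)/6$ (see [V], Chapter V). Their traces are $3,-1,0$, which gives (\ref{hilb}). For $p=5$ there is one ideal class. Its group is icosahedral and fixes no vector. The lemma is proved.

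\medskip
For $p=29$ we have $\zeta_K(-1)=1/2$ and ${\rm cl}(-116)=6$, so (\ref{hilb}) equals $0$. For $p=37$ we have $\zeta_K(-1)=5/6$ and ${\rm cl}(-148)=2$, so it equals $1$. In general $\zeta_K(-1)\ge p^{3/2}/360$ and ${\rm cl}(-4p)=O(\sqrt p\log p)$, so (\ref{hilb}) is $\gg p^{3/2}$ for large $p$.

\medskip
{\bf 2. Small conductors}.

\begin{lemma}\label{small} $h_5(p)=0$ for $p\le43$.
\end{lemma}

{\bf Proof}. We apply the explicit formula to $L(s,\pi)$, following Odlyzko, Poitou and Mestre [Me]. The gamma factor is $\prod\Gamma_\R(s+a)$, where $a$ runs over $0,1,2,2,3$. Put $l=\log2$ and
$$f(u)=1-\frac{5u+60u^2-50u^3+6u^5}{21}\quad(0\le u\le1),\qquad f(u)=0\quad(u\ge1).$$
The even extension of $f$ is the normalized autocorrelation of the function $1+6t(1-t)$ on $[0,1]$. So it is nonnegative and positive definite.

Take the test function $f(|x|/l)/\cosh(x/2)$. Its transform has nonnegative real part in the critical strip. It vanishes at the logarithms of all prime powers. The explicit formula therefore gives
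$$
\log p\ \ge\ 5\log\pi+\int_0^\infty\frac{f(x/l)\,G(x)-5e^{-2x}}{x}\,dx,
$$
where
$$G(x)=\frac{2x\,B(x)}{\sinh x},\qquad B(x)=\frac{\sum_ae^{-ax}}{1+e^{-x}}=e^{-x}+e^{-2x}+\frac1{1+e^{-x}}.$$
We have $B(0)=5/2$ and $B'(0)=-11/4$. On $[0,l]$ we have $B\le5/2$ and $B''\ge1$. Since $x/\sinh x\ge1-x^2/6$, it follows that $G(x)\ge5-11x/2$ there. Further,
$$\int_0^1\frac{1-f(u)}u\,du=\frac{293}{315},\qquad\int_0^1f(u)\,du=\frac{10}{21}.$$
Writing $\gamma_E$ for Euler's constant, we get
$$\log p\ \ge\ 5\,(\log2\pi+\gamma_E+\log l)-\frac{293}{63}-\frac{55}{21}\,l\ =\ 3.776\ldots\ >\ \log43 .$$
The lemma is proved.

\medskip
The two lemmas show that
\begin{equation}\label{par}
\mbox{$h(37)$ is odd, while $h(5)$, $h(29)$, $h(59)$ and $h(67)$ are even.}
\end{equation}

\section{Proofs of the main theorems}

{\bf 1. Proof of Theorem \ref{A}}. The first claim is part of Proposition \ref{fr} c).

The depth graded algebra of ${\cal Z}(\mu_p)$ is a connected commutative Hopf algebra, so it is free. Its indecomposables map onto $\cC_{\bullet,\bullet}$. Comparing dimensions in each weight shows that this map is bijective. Hence
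$$\sum d_{m,m}(p)\,t^m=\prod(1-t^m)^{-\dim\cC_{m,m}}.$$
By Sections 4 and 5, the difference $\dim D_m-\dim\cC_{m,m}$ equals $1,0,0,0,h(p)$ for $m=1,\dots,5$. The formula now follows from Proposition \ref{formal} b).

\medskip
{\bf 2. Proof of Theorem \ref{B}}. For $m>1$ the space ${\cal D}_{m,m}$ is the quotient of $(F(\Z^m)\otimes M)_{GL_m(\Z)}$ by the dual shuffles ([G], s.~1.6). So ${\cal D}_{4,4}=D_4$ by (\ref{gon}), and ${\cal D}_{5,5}$ maps onto $D_5$ by Theorem \ref{five}. Apply Theorems \ref{four} and \ref{55}, and Lemma \ref{selfdual} b).

\medskip
{\bf 3. Proof of Theorem \ref{C}}. Let $H$ be a polynomial that takes integer values at all large primes. These primes are dense in $\Z_2^*$. So
$$H(1+2x)=\sum_kc_k\binom xk,\qquad c_k\in\Z_2.$$

a) Suppose that $d_{5,5}(p)$ is a polynomial for $p\ge29$. By Theorem \ref{A}, $h(p)=H(p)$ for such an $H$ and all $p\ge29$.

An element $g\ne1$ of $GL_5(\Z)$ fixes at most $p^4$ vectors modulo $p$ once $p$ is large. So the normalized characters of $M$ tend to the regular character. By Kazhdan's inequality (see [L], Chapter 13), $\limsup h(p)/p^5$ is at most the sixth $L^2$-Betti number of $GL_5(\Z)$. This number is zero by Borel's theorem ([L], Theorem 5.12). Therefore $\deg H\le4$.

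Modulo $2$, the difference $\binom{x+4}k-\binom xk$ is $0$ for $k\le3$ and $1$ for $k=4$. So $H(n+8)-H(n)\equiv c_4\pmod2$ for every odd $n$. Taking $n=29$ and $n=59$ contradicts (\ref{par}).

b) Suppose that $d_1(p),\dots,d_5(p)$ are polynomials for $p\ge5$. Then so is $\sum_m\dim\cC_{5,m}$. The numbers $\dim\cC_{5,1}$, $\dim\cC_{5,3}$ and $\dim\cC_{5,5}+h(p)$ are polynomials as well, by Lemma \ref{53}, Theorem \ref{55} and Proposition \ref{formal}. Hence
$$H(p)=h(p)-\dim\cC_{5,2}-\dim\cC_{5,4}$$
is a polynomial. It is $O(p^5)$, so its degree is at most five.

Complex conjugation acts by $-1$ on $\cC_{5,2}$ and $\cC_{5,4}$. For $p\equiv1\pmod4$ it is a square in ${\rm Gal}(\Q(\mu_p)/\Q)$, so these rational vector spaces have even dimension. Thus $H(5)$ is even and $H(37)$ is odd, by (\ref{par}). But $\binom{18}k\equiv\binom2k\pmod2$ for $k\le5$, which gives $H(37)\equiv H(5)\pmod 2$. The theorem is proved.

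\vskip 3mm\noindent
{\bf REFERENCES}
\begin{itemize}
\item[{[A]}] Arthur J.: {\it The endoscopic classification of representations}. AMS Colloq. Publ. 61, 2013.
\item[{[AMP]}] Ash A., Miller J., Patzt P.: {\it Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n\Z$ and $GL_n\Z$}. arXiv:2404.13776.
\item[{[AR]}] Asgari M., Raghuram A.: {\it A cuspidality criterion for the exterior square transfer of cusp forms on $GL(4)$}. arXiv:0712.4315.
\item[{[Br]}] Brown F.: {\it Depth-graded motivic multiple zeta values}. Compos. Math. 157 (2021), 529--572.
\item[{[CL]}] Chenevier G., Lannes J.: {\it Automorphic forms and even unimodular lattices}. Springer, 2019.
\item[{[CRR]}] Charlton S., Radchenko D., Rudenko D.: {\it Multiple polylogarithms and the Steinberg module}. arXiv:2505.02202.
\item[{[F]}] Franke J.: {\it Harmonic analysis in weighted $L_2$-spaces}. Ann. Sci. \'Ec. Norm. Sup. 31 (1998), 181--279.
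\item[{[G]}] Goncharov A.B.: {\it Periods and mixed motives}. arXiv:math/0202154.
\item[{[G1]}] Goncharov A.B.: {\it Multiple polylogarithms, cyclotomy and modular complexes}. Math. Res. Lett. 5 (1998), 497--516.
\item[{[G2]}] Goncharov A.B.: {\it The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}({\mathbb P}^1-(\{0,\infty\}\cup\mu_N))$}. Duke Math. J. 110 (2001), 397--487.
\item[{[G3]}] Goncharov A.B.: {\it Motivic fundamental group of ${\mathbb G}_m-\mu_N$ and modular manifolds}. arXiv:1910.10321.
\item[{[GR]}] Goncharov A.B., Rudenko D.: {\it Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}. arXiv:1803.08585.
\item[{[H]}] Horozov I.: {\it Euler characteristics of a family of congruence subgroups of $GL_m(\Z)$}. arXiv:2603.13984.
\item[{[K]}] Krishnamurthy M.: {\it Determination of cusp forms on $GL(2)$ by coefficients restricted to quadratic subfields}, with an appendix by D. Prasad and D. Ramakrishnan. J. Number Theory 132 (2012), 1359--1384.
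\item[{[L]}] L\"uck W.: {\it $L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.
\item[{[LS]}] Lee R., Szczarba R.H.: {\it On the torsion in $K_4(\Z)$ and $K_5(\Z)$}. Duke Math. J. 45 (1978), 101--129.
\item[{[Ma]}] Malkin N.: {\it Shuffle relations for Hodge and motivic correlators}. arXiv:2003.06521.
\item[{[Me]}] Mestre J.-F.: {\it Formules explicites et minorations de conducteurs de vari\'et\'es alg\'ebriques}. Compos. Math. 58 (1986), 209--232.
\item[{[MPW]}] Miller J., Patzt P., Wilson J.: {\it On rank filtrations of algebraic $K$-theory and Steinberg modules}. arXiv:2303.00245.
\item[{[MW]}] M{\oe}glin C., Waldspurger J.-L.: {\it Le spectre r\'esiduel de $GL(n)$}. Ann. Sci. \'Ec. Norm. Sup. 22 (1989), 605--674.
\item[{[R]}] Ramakrishnan D.: {\it Modularity of solvable Artin representations of $GO(4)$-type}. arXiv:math/0102231.
\item[{[V]}] Vign\'eras M.-F.: {\it Arithm\'etique des alg\`ebres de quaternions}. Lecture Notes in Math. 800, 1980.
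\item[{[Z]}] Zhao J.: {\it Multiple polylogarithm values at roots of unity}. arXiv:0810.1064.
\end{itemize}

\end{document}
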